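\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathfrak m}
\newcommand{\X}{\mathsf X}
\newcommand{\T}{\mathsf T}
\newcommand{\M}{\mathsf M}
\newcommand{\y}{\mathsf y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Strichartz estimates on sub-Riemannian manifolds]{Strichartz estimates for the wave equation on sub-Riemannian manifolds of arbitrary step}
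\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Strichartz estimates for the wave equation of a sublaplacian on every closed equiregular sub-Riemannian manifold of dimension at least two. They hold with no loss of derivatives, for an arbitrary smooth metric, in two situations: when the distribution is locally that of a stratified group of any step, and when it has step two and the maximal rank of its Levi forms is constant. This covers all equiregular manifolds of dimension two, three and four. The proof uses approximate symmetries in place of a parametrix. One ingredient is a decay rate $|t|^{-1/3}$ for waves on every stratified group other than the line, which improves to $|t|^{-1/2}$ when the center is the last layer.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Strichartz inequalities}
Strichartz inequalities bound a space-time Lebesgue norm of a wave by a Sobolev norm of its data, using fewer derivatives than Sobolev embedding requires. For the wave equation on a closed Riemannian manifold they hold, locally in time, with the regularity dictated by scaling~\cite{Ka,MSS}. The reason is that the propagator is a Fourier integral operator, to which stationary phase applies on a time interval independent of the frequency.

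For sublaplacians, the corresponding theory has been developed on groups of step two. Bahouri, G\'erard and Xu~\cite{BGX} proved that waves on the Heisenberg group decay at the optimal rate $|t|^{-1/2}$. Del Hierro~\cite{DH} treated H-type groups; see~\cite{BF,ST} for recent developments. Bahouri, Fermanian-Kammerer and Gallagher~\cite{BFG} studied the Schr\"odinger equation on step two groups under a maximal rank condition. All these works rest on the explicit spectrum of the harmonic oscillator. Such formulas are already missing on the Engel group~\cite{BBGL}.

On a manifold there is a second obstacle. Geodesics have conjugate points at arbitrarily small times, and the usual parametrix is only valid away from the characteristic set~\cite{MMN}. Inside that set, waves travel at an arbitrarily small speed~\cite{Le}. Martini and M\"uller~\cite{MM1,MM2} have constructed parametrices on M\'etivier groups and their products, in order to prove fixed time $L^p$ bounds, and describe this as a step towards manifolds. We know of no published Strichartz inequality for subelliptic waves that applies to general metrics on a closed manifold, or to groups of arbitrary step.

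In this paper we obtain such inequalities on all closed equiregular manifolds. For two large classes we reach the regularity dictated by scaling, which is optimal.

\subsection{Equiregular manifolds}
Let $M$ be a closed connected manifold of dimension $n\geq2$. We fix a bracket generating subbundle $\cH\subset TM$ of rank $m$, a smooth metric on $\cH$, and a smooth positive density. In a local orthonormal frame of $\cH$, the sublaplacian is
\[
L=\sum_{j=1}^mX_j^*X_j,\qquad\text{and we set}\quad\|f\|_{H^\gamma}=\|(1+L)^{\gamma/2}f\|_{L^2(M)}.
\]
Let $\cH^j$ be spanned by the brackets of length at most $j$ of sections of $\cH$, with $\cH^0=0$. We assume that $M$ is \emph{equiregular}: each $\cH^j$ has constant rank. The \emph{step} $s$ is the first index with $\cH^s=TM$. The \emph{homogeneous dimension} is $Q=\sum_jj\,\mathrm{rank}(\cH^j/\cH^{j-1})$.

The model is a stratified group $G$. Its Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$ satisfies $[\g_1,\g_j]=\g_{j+1}$, and $\cH$ and its metric are left invariant, with $\cH_e=\g_1$. We identify $G$ with $\g$ through the exponential map. The center of $\g$ is denoted by $\z$. The dilation $\delta_r$ is multiplication by $r^j$ on $\g_j$.

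If $s=2$, complete $X_1,\dots,X_m$ to a frame of $TM$ by vector fields $T_k$, and write $[X_i,X_j]=\sum_kc_{ij}^kT_k$ modulo $\cH$. The \emph{Levi forms} at $x$ are the skew-symmetric matrices
\[
J_x(\mu)=\Big(\sum_kc_{ij}^k(x)\mu_k\Big)_{i,j},\qquad\mu\in\R^{n-m}.
\]

\subsection{Assumptions and examples}
Our sharp results require one of the following two properties. Both concern the distribution alone, and leave the metric and the density arbitrary.

\begin{assumption}\label{flat}
The pair $(M,\cH)$ is locally diffeomorphic to a fixed stratified group with its horizontal distribution.
\end{assumption}

\begin{assumption}\label{rank}
The step is two, and $\max_\mu\mathrm{rank}\,J_x(\mu)$ does not depend on $x$.
\end{assumption}

\subsubsection{Flat distributions}
By the normal forms of Darboux and Engel~\cite{Mo}, Assumption~\ref{flat} holds for contact, even-contact and Engel distributions. It therefore holds whenever $n\leq4$. It also holds on every compact quotient of a stratified group by a lattice, which gives examples of every step.

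\subsubsection{Distributions of step two}
Assumption~\ref{rank} holds as soon as, at each point, some Levi form has rank at least $m-1$. This includes all fat distributions, and all step two distributions of maximal corank $m(m-1)/2$. It also holds for homogeneous distributions of step two. The tangent group is allowed to vary from point to point.

\subsection{Main results}
Throughout, $\chi$ is a function in $C_c^\infty(0,\infty)$. We consider the inequality
\begin{equation}\label{str}
\|e^{it\sqrt L}f\|_{L^q([0,1];L^p(M))}\leq C\|f\|_{H^\gamma},\qquad 2<p,q<\infty .
\end{equation}
Sobolev embedding gives it with $\gamma=Q(\frac12-\frac1p)$.

\begin{theorem}\label{main}
Suppose that Assumption~\ref{flat} or Assumption~\ref{rank} holds. There are $\sigma,\beta\in(0,1)$ such that, for $0<h\leq1$ and $t\neq0$,
\begin{equation}\label{disp}
\|e^{it\sqrt L}\chi(h\sqrt L)\|_{L^1\to L^\infty}\leq Ch^{-Q}\big((h/|t|)^\sigma+|t|^\beta\big).
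\end{equation}
If $q(1-2/p)>q_0:=2/\sigma+2/\beta$, then \eqref{str} holds with
\[
\gamma=Q\Big(\frac12-\frac1p\Big)-\frac1q ,
\]
and it fails for every smaller $\gamma$. Under Assumption~\ref{flat} one can take $\sigma=1/3$, $\beta=1/8$ and $q_0=22$, whatever the step.
\end{theorem}

Without either assumption, a fraction $1/s$ of the gain remains.

\begin{theorem}\label{general}
For every closed connected equiregular manifold of dimension $n\geq2$ and step $s$, there is $q_0<\infty$ such that \eqref{str} holds with
\[
\gamma=Q\Big(\frac12-\frac1p\Big)-\frac1{sq}\qquad\text{whenever }q(1-2/p)>q_0 .
\]
\end{theorem}

The proofs use the following result on groups.

\begin{theorem}\label{group}
Let $G$ be a stratified group of dimension at least two. Set $\sigma=1/2$ if $\z=\g_s$ or $\z\cap\g_1\neq0$, and $\sigma=1/3$ otherwise. Then
\[
\|e^{it\sqrt L}\chi(\sqrt L)\|_{L^1(G)\to L^\infty(G)}\leq C(1+|t|)^{-\sigma}.
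\]
\end{theorem}

The exponent $1/2$ thus holds on all groups of step two, all free nilpotent groups and all filiform groups. It is attained on the Heisenberg group~\cite{BGX}. By~\cite{KT}, scaling and Littlewood--Paley theory, Theorem~\ref{group} gives the global, scale invariant Strichartz inequalities on $G$ for $\frac1q\leq\sigma(\frac12-\frac1p)$ and $p<\infty$.

\begin{remark}
Optimality in Theorem~\ref{main} refers to the number of derivatives. We do not claim that the range of $(p,q)$ is optimal. We also do not decide whether the loss in Theorem~\ref{general} is necessary, or whether $1/3$ can always be replaced by $1/2$ in Theorem~\ref{group}.
\end{remark}

\subsection{Strategy of the proof}
On a group, we apply stationary phase along the orbits of the dilations, as is done in~\cite{BGX,DH} when the spectrum is explicit. The center contributes a polynomial phase. The other variables contribute a matrix coefficient, whose decay exactly compensates for its oscillation. No knowledge of the eigenvalues is needed.

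On a manifold, comparison with the tangent group only reaches a time which is a positive power of $h$. To go further we use Klainerman's vector fields~\cite{Kl1}; see~\cite{Kl2} for their use in proving Strichartz inequalities. The scaling field almost commutes with the equation. So a wave which is large at one point stays large along a curve for a while, and this contradicts short time dispersion. In step two the scaling field has too large an error. There we show that the wave stays near a vertical submanifold if the Levi forms are generically invertible, and we use Lorentz boosts along their kernels if they are not.

The bound \eqref{disp} does not tend to zero with $h$, so the usual $TT^*$ argument does not apply. It does limit the number of times at which a wave can refocus, and this is enough. Counting refocusing times is an idea of Koch, Smith and Tataru~\cite{KST}, who used it for Lipschitz Riemannian metrics.

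\subsection{Organization of the paper}
Section~\ref{s2} reduces the inequalities on $M$ to a kernel bound. Theorem~\ref{group} is proved in Section~\ref{s3}. The kernel bound is proved in Section~\ref{s4} for flat and for general distributions, and in Section~\ref{s5} under Assumption~\ref{rank}. Section~\ref{s6} deals with optimality. The Appendix contains a uniformity statement needed only for Theorem~\ref{general}.

We write $\la t\ra=1+|t|$. Implicit constants never depend on $h$, on time, or on the points considered. For a word $I=(i_1,\dots,i_k)$ in $\{1,\dots,m\}$, we set $X^I=X_{i_1}\cdots X_{i_k}$ and $|I|=k$.

\section{Reduction to a kernel bound}\label{s2}

\subsection{Rescaling}
Fix $0<h\leq1$ and set
\[
P=h\sqrt L,\qquad\X_j=hX_j,\qquad\Box=\partial_t^2+P^2 .
\]
Norms $\|\cdot\|_p$ and kernels on $M$ are taken with respect to $h^{-Q}$ times the given density. We write $\|u\|_{(N)}=\|(1+P^2)^Nu\|_2$, and $B(x,R)$ is the Carnot--Carath\'eodory ball of radius $hR$. We use four classical facts.
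\begin{enumerate}
\item[(P1)] Solutions of $\Box u=0$ propagate at most from $B(x,R)$ to $B(x,R+|t|)$ in time $t$~\cite{Si}.
\item[(P2)] For $|I|\geq1$, we have $\|\X^Iu\|_2\lesssim\|Pu\|_{(|I|)}$. This is the maximal subelliptic estimate~\cite{RS}, applied to $u$ minus its mean.
\item[(P3)] The ball $B(x,1)$ has measure comparable to $1$, and $\|u\|_\infty\lesssim\|u\|_{(Q)}$. The latter follows from the Gaussian heat kernel bounds~\cite{JS}.
\item[(P4)] The Littlewood--Paley inequalities for $\sqrt L$ hold in $L^p$, $1<p<\infty$. They follow from the same bounds and the multiplier theorem of~\cite{DOS}.
\end{enumerate}
We also use the energy inequality: the quantity $\|\partial_tu\|_{(N)}+\|Pu\|_{(N)}$ at time $t$ is controlled by its initial value plus $\int_0^t\|\Box u\|_{(N)}$.

Choose an even positive Schwartz function $\psi$ whose Fourier transform is supported in $[-\frac12,\frac12]$. Let $f_x$ be the kernel of $\psi(P)$ with one variable fixed at $x$. By (P1) and (P3), both $f_x$ and $\psi(P)f_x$ are supported in $B(x,1)$ and bounded in every norm $\|\cdot\|_{(N)}$. In particular $\|f_x\|_1\lesssim1$. Define
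\[
K(t,x,x')=\la\cos(tP)f_x,f_{x'}\ra=\big(\cos(tP)\psi(P)f_x\big)(x').
\]
This kernel is bounded and even in $t$.

\subsection{Counting the refocusing times}

\begin{proposition}\label{reduction}
Let $\kappa\geq1$ and $\sigma,\beta\in(0,1)$. Suppose that, for some $\eps_0>0$,
\begin{equation}\label{goal}
|K(t,x,x')|\lesssim t^{-\sigma}+(ht^\kappa)^\beta\qquad\text{whenever }t\geq1\text{ and }ht^\kappa\leq\eps_0 .
\end{equation}
Then \eqref{str} holds with $\gamma=Q(\frac12-\frac1p)-\frac1{\kappa q}$ for $q(1-\frac2p)>q_0:=\frac2\sigma+\frac2{\kappa\beta}$. If $\kappa=1$, then \eqref{disp} holds as well.
\end{proposition}

\begin{proof}
Since $K$ is bounded, $|K|\lesssim\la t\ra^{-\sigma}+(h|t|^\kappa)^\beta$ for all $t$. Let $\varrho$ be the Schwartz function with Fourier transform $2\chi/\psi^2$, which vanishes on the negative half-line. Then
\[
e^{itP}\chi(P)=\int\varrho(\tau)\cos((t-\tau)P)\psi(P)^2\,d\tau .
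\]
Hence, for every $\chi$, the kernel of $e^{itP}\chi(P)$ is bounded by
\begin{equation}\label{half}
C_0\big(|t|^{-\sigma}+(|t|/T)^{\kappa\beta}\big),\qquad T=h^{-1/\kappa}.
\end{equation}
For $\kappa=1$, this is \eqref{disp}.

Let $\|f\|_2=1$ and $u(t)=e^{itP}\chi(P)f$, so that $\|u(t)\|_\infty\lesssim1$. We have $u(t,x)=\la f,e(t,x)\ra$, where $\la e(t',x'),e(t,x)\ra$ is the kernel of $e^{i(t-t')P}|\chi|^2(P)$. Let $0<a\lesssim1$, and cover $[0,T]$ by $O(a^{-2/\kappa\beta})$ intervals of length $T(a^2/2C_0)^{1/\kappa\beta}$.

In one of these intervals, let $E$ be the set of times where $\|u(t)\|_\infty>a$. Choose measurably points $x(t)$ and unimodular numbers $c(t)$ with $\la f,c(t)e(t,x(t))\ra>a$ on $E$. By Cauchy--Schwarz and \eqref{half},
\[
a^2|E|^2\leq\Big\|\int_Ec(t)e(t,x(t))\,dt\Big\|_2^2\leq C|E|^{2-\sigma}+\frac{a^2}2|E|^2 .
\]
Thus $|E|\lesssim a^{-2/\sigma}$. Summing over the intervals gives
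\[
|\{t\in[0,T]:\|u(t)\|_\infty>a\}|\lesssim a^{-q_0}.
\]
Since $\|u(t)\|_p\lesssim\|u(t)\|_\infty^{1-2/p}$, the function $u$ is bounded in $L^q([0,T];L^p)$ in the stated range.

We add these estimates over $O(h^{-1+1/\kappa})$ consecutive intervals of length $T$, and return to the original variables. This gives
\[
\|e^{it\sqrt L}\chi(h\sqrt L)f\|_{L^q([0,1];L^p(M))}\lesssim h^{-\gamma}\|f\|_{L^2(M)} .
\]
Since $p,q\geq2$, (P4) and Minkowski's inequality yield \eqref{str}.
\end{proof}

\section{Dispersion on stratified groups}\label{s3}

In this section $P=\sqrt L$ acts on $G$, and $k_F$ is the convolution kernel defined by $F(P)u=u*k_F$. We write $k_t$ for the kernel of $e^{itP}\chi(P)$, and assume $t\geq1$. The algebra $\g$ carries a scalar product for which the layers are orthogonal.

\subsection{Preliminaries}\label{prelim}
By Hulanicki's theorem~\cite{Hu}, the map $F\mapsto k_F$ is continuous from $C_c^\infty(0,\infty)$ to the Schwartz space. By~\cite{Ch}, $\|k_F\|_2^2=c\int_0^\infty|F(\lambda)|^2\lambda^{Q-1}d\lambda$. Writing $F$ as a product of two factors, we deduce
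\begin{equation}\label{trivial}
\|k_F\|_\infty\leq c\int_0^\infty|F(\lambda)|\lambda^{Q-1}d\lambda .
\end{equation}

We shall need uniformity over \emph{compact families} of groups. By this we mean compact sets of stratified brackets $c$ on a fixed graded Euclidean space $\R^n$. Each such group is a quotient of the free group of rank $m$ and step $s$, through a linear surjection which is polynomial in $c$. Its kernel $k_F$ is the push-forward of the kernel on the free group. Hence the Schwartz bounds are uniform, and so is the constant in \eqref{trivial}. A dyadic decomposition then shows that (P2) holds on $G$ (with $h=1$), uniformly in the family.

Suppose first that $\z\cap\g_1\neq0$. Then $G=\R\times G'$ and $L=-\partial^2+L'$. The function $k_t(x_0,\cdot)$ is the kernel of $F(\sqrt{L'})$, where
\[
F(\lambda)=\frac1{2\pi}\int e^{ix_0\xi+it\sqrt{\xi^2+\lambda^2}}\chi\big(\sqrt{\xi^2+\lambda^2}\big)\,d\xi .
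\]
This function has bounded support, and $|F(\lambda)|\lesssim t^{-1/2}\lambda^{-1}$ by van der Corput's lemma. Applying \eqref{trivial} on $G'$ gives $|k_t|\lesssim t^{-1/2}$, unless $G=\R^2$, where this bound is classical. From now on we assume $\z\cap\g_1=0$.

\subsection{Representation of the kernel}
Fix real functions $\varphi,\varphi^\sharp\in C_c^\infty(0,\infty)$ with $\int\varphi^2\,d\lambda/\lambda=1$ and $\varphi^\sharp\varphi=\varphi$. Set $f=k_\varphi$ and $f^\sharp=k_{\varphi^\sharp}$, so that $f=f^\sharp*f=f*f^\sharp$. Let $\Lambda(g)u=u(g^{-1}\,\cdot\,)$. Then $k_{F\varphi^2}(g)=\la F(P)f,\Lambda(g)f\ra$. Inserting $1=\int\varphi(P/r)^2dr/r$ and rescaling, we find
\begin{equation}\label{rep}
k_t(g)=\int_I\big\la e^{itrP}\chi(rP)f,\Lambda(\delta_rg)f\big\ra\,r^{Q-1}dr ,
\end{equation}
where $I$ is a fixed compact interval of $(0,\infty)$.

Let $D$ be multiplication by $j$ on $\g_j$, and define
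\[
W(g)=g^{-1}\frac d{dr}\Big|_{r=1}\delta_rg\in\g .
\]
Then $W(\delta_rg)=\delta_rW(g)$, and $W(Z\cdot g)=DZ+W(g)$ for $Z\in\z$. The next two lemmas are proved in Section~\ref{lemmas}.

\begin{lemma}\label{coef}
For $u$ in a bounded subset of the Schwartz space,
\[
\|f^\sharp*\Lambda(g)u\|_2\lesssim(1+\|\ad_{W(g)}\|)^{-1/2}.
\]
\end{lemma}

\begin{lemma}\label{osc}
Let $\phi$ be a real polynomial of degree at most $s$, and set
\[
\omega=\max\Big(1,\ \min_{r\in I}\max\big(|\phi'(r)|^{1/2},\max_{j\geq2}|\phi^{(j)}(r)|^{1/j}\big)\Big).
\]
For every $\rho\geq1$ and $a\in H^1(I)$,
\[
\Big|\int_Ie^{i\phi}a\,dr\Big|\lesssim\omega^{-1}\big(\rho^{1/2}\|a\|_{L^2(I)}+\rho^{-1/2}\|a'\|_{L^2(I)}\big).
\]
\end{lemma}

For $Z\in\z$, the self-adjoint operators $\mu(Z)=-iZ$ commute with each other, with $P$, and with left translations. Let $\m$ be the joint spectral measure of $(P,\mu)$ associated with $f$. We write its variables as $(E,\mu)\in(0,\infty)\times\z^*$. It has three properties.
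\begin{itemize}
\item On its support, $E$ is comparable to $1$.
\item On its support, $\mu$ is bounded, because $\|Z^Nf\|_2\leq\|Zf^\sharp\|_1^N\|f\|_2$.
\item Its marginal in $\mu$ has a bounded density. Indeed this density is the squared $L^2(\z^\perp)$ norm of the partial Fourier transform of $f$ along $\z$.
\end{itemize}

Write $g=Z\cdot g'$, where $DZ$ is the orthogonal projection of $W(g)$ on $\z$. Then $V=W(g')$ is orthogonal to $\z$, so
\begin{equation}\label{rho}
\rho:=1+|V|\lesssim1+\|\ad_V\| .
\end{equation}
Let $A(r)\in L^2(\m)$ be defined by
\[
\la\Psi(P,\mu)f,\Lambda(\delta_rg')f\ra=\int\Psi\,A(r)\,d\m,\qquad\Psi\in L^2(\m).
\]
Left convolution with $f^\sharp$ is self-adjoint and fixes $\Psi(P,\mu)f$. Moreover
\[
\partial_r\Lambda(\delta_rg')f=r^{-1}\Lambda(\delta_rg')\,d\Lambda(\delta_rV)f .
\]
Therefore Lemma~\ref{coef} gives, for $r\in I$,
\begin{equation}\label{amp}
\|A(r)\|_{L^2(\m)}\lesssim\rho^{-1/2},\qquad\|A'(r)\|_{L^2(\m)}\lesssim\rho^{1/2}.
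\end{equation}
If $Z_j$ is the component of $Z$ in $\g_j$, formula \eqref{rep} becomes
\[
k_t(g)=\int\!\!\int_Ie^{i\phi(r)}\chi(rE)r^{Q-1}A(r)\,dr\,d\m,\qquad\phi(r)=tEr+\sum_{j=2}^s\mu(Z_j)r^j .
\]
By Lemma~\ref{osc}, \eqref{amp} and Cauchy--Schwarz, the powers of $\rho$ cancel:
\begin{equation}\label{omega}
|k_t(g)|^2\lesssim\int\omega(E,\mu)^{-2}\,d\m .
\end{equation}

\subsection{End of the proof of Theorem~\ref{group}}
Fix a small constant $\epsilon>0$. Suppose that $|Z_i|\leq\epsilon t$ for every $i$ except possibly one index $j\geq2$. This is always the case when $\z=\g_s$. Then
\[
(j-1)\phi'(r)-r\phi''(r)=(j-1)tE+O(\epsilon t).
\]
Hence $\omega\gtrsim t^{1/2}$, and \eqref{omega} gives $|k_t(g)|\lesssim t^{-1/2}$.

Otherwise $|Z_j|,|Z_l|>\epsilon t$ for some $2\leq j<l$. Let $\Omega\geq1$, and fix a $1/\Omega$-net of $I$ with $O(\Omega)$ points. If $\omega\leq\Omega$, Taylor's formula shows that at some point $r$ of the net
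\[
|\phi''(r)|\lesssim\Omega^2,\qquad|\phi'''(r)|\lesssim\Omega^3 .
\]
When the other components of $\mu$ are fixed, the affine map $(\mu(Z_j),\mu(Z_l))\mapsto(\phi''(r),\phi'''(r))$ has determinant
\[
jl(j-1)(l-1)(l-j)r^{j+l-5}\neq0 .
\]
By the properties of $\m$, each point of the net therefore accounts for a set of measure $O(\Omega^5t^{-2})$. So $\m\{\omega\leq\Omega\}\lesssim\Omega^6t^{-2}$. Summing over dyadic $\Omega\leq t^{1/3}$ gives $\int\omega^{-2}d\m\lesssim t^{-2/3}$. This proves Theorem~\ref{group}.\qed

\begin{remark}\label{uniform}
In a compact family, the only constant above that may fail to be uniform is the one in \eqref{rho}. It is uniform if $\dim\z$ is constant, and it is not needed if $g$ is central. The Appendix shows that every compact family admits a uniform bound with some $\sigma>0$.

Whenever a uniform bound holds with exponent $\sigma$, scaling and a dyadic decomposition give
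\begin{equation}\label{data}
\|\cos(tP)u\|_\infty\lesssim\la t\ra^{-\sigma}\big(\|u\|_1+\|L^Qu\|_1\big).
\end{equation}
The sum over low frequencies converges because $Q>\sigma$.
\end{remark}

\subsection{Proofs of Lemmas~\ref{coef} and~\ref{osc}}\label{lemmas}

\begin{proof}[Proof of Lemma~\ref{coef}]
Let $A=\Ad_g$, which has determinant $1$. The functions $f^\sharp*f^\sharp$ and $Y\mapsto\la\Lambda(Y)u,u\ra$ are Schwartz, so
\begin{align*}
\|f^\sharp*\Lambda(g)u\|_2^2&=\int(f^\sharp*f^\sharp)(Y)\,\la\Lambda(A^{-1}Y)u,u\ra\,dY\\
&\lesssim\int\big(1+|Y|^2+|A^{-1}Y|^2\big)^{-n}dY=C\det(1+A^{T}A)^{-1/2}.
\end{align*}
By the Cauchy--Binet formula, $\det(1+A^TA)$ is the sum of the squares of all minors of $A$, including the empty one. It thus suffices to bound $\ad_{W(g)}$ by these minors.

Differentiating $\Ad_{\delta_rg}=r^DAr^{-D}$ gives $\ad_{W(g)}=A^{-1}DA-D$. We have $D=\sum_{j=1}^s\Pi_j$, where $\Pi_j$ is the projection on $\g_j\oplus\dots\oplus\g_s$. In the block decomposition defined by $\Pi_j$,
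\[
A=\begin{pmatrix}A_1&0\\A_3&A_2\end{pmatrix},\qquad A^{-1}\Pi_jA-\Pi_j=\begin{pmatrix}0&0\\A_2^{-1}A_3&0\end{pmatrix}.
\]
Since $\det A_2=1$, Cramer's rule shows that the entries of $A_2^{-1}A_3$ are minors of $A$ up to sign.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{osc}]
Let $N=\rho^{1/2}\|a\|_2+\rho^{-1/2}\|a'\|_2$. Then $\|a\|_\infty\lesssim N$, so we may assume $\omega>1$. Split $I$ into a bounded number of intervals, on each of which either $|\phi'|\geq\omega^2$, or $|\phi^{(j)}|\geq\omega^j$ for a fixed $j\geq2$. In the second case the set $\{|\phi'|\leq\lambda\}$ has measure $O((\lambda/\omega^j)^{1/(j-1)})$. In the first case it is empty unless $\lambda\geq\omega^2$. Consequently
\begin{equation}\label{sub}
|\{r\in I:|\phi'(r)|\leq\lambda\}|\lesssim\lambda/\omega^2\qquad\text{for }\lambda\geq\omega .
\end{equation}

Take $\lambda=\max(\rho,\omega)$. The set in \eqref{sub} contributes $O(N/\omega)$ to the integral: use $\|a\|_\infty$ if $\rho\leq\omega$, and $\|a\|_2$ otherwise. Its complement is a bounded union of intervals on which $\phi'$ is monotone. There $\|1/\phi'\|_2\lesssim\lambda^{-1/2}\omega^{-1}$, by \eqref{sub} and a dyadic decomposition. Integration by parts bounds the remaining contribution by
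\[
C\lambda^{-1}\|a\|_\infty+C\lambda^{-1/2}\omega^{-1}\|a'\|_2\lesssim N/\omega .\qedhere
\]
\end{proof}

\section{The scaling vector field}\label{s4}

We return to $M$, with the notation of Section~\ref{s2}. Set $\kappa=1$ if Assumption~\ref{flat} holds, and $\kappa=s$ otherwise. We prove \eqref{goal} with this value of $\kappa$.

\subsection{Approximation by the tangent group}
We use the nilpotent approximation theorem~\cite{RS,Be} in the following form. Near each $x\in M$ there are coordinates $z$, centered at $x$ and valued in a stratified group $G_x$, such that
\begin{equation}\label{chart}
X_j=\hat X_j+\sum_{w_k\leq\kappa}a_{jk}(z)\hat X_k,\qquad a_{jk}(z)=O(|z|_G^{w_k}).
\end{equation}
Here $(\hat X_k)_{k\leq n}$ is a graded basis of left invariant fields, $w_k$ is the degree of $\hat X_k$, and $|z|_G$ is a homogeneous norm, comparable to the distance to $x$. The size of the charts and all $C^\infty$ bounds are uniform in $x$, and the groups $G_x$ lie in a compact family.

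For $\kappa=s$, one takes the exponential coordinates of an adapted frame. Under Assumption~\ref{flat}, one takes a chart preserving the distribution, followed by a left translation. Then the $X_j$ are horizontal in $G$, and we let $\hat X_j$ be the left invariant field equal to $X_j$ at the origin. This gives \eqref{chart} with $\kappa=1$.

By Remark~\ref{uniform}, inequality \eqref{data} holds on $G_x$, uniformly in $x$, for some $\sigma\in(0,1)$. Under Assumption~\ref{flat} the groups $G_x$ are isomorphic, and $\sigma$ is the exponent of Theorem~\ref{group}. Objects on $G_x$ carry a hat.

We now replace the point $z$ by $\delta_hz$, so that $B(x,R)$ is comparable to $\{|z|_G\leq R\}$. The $L^2$ norms on $M$ and on $G_x$ are then equivalent in the chart. Let $D=\sum w_kz_k\partial_{z_k}$ be the vector field generating the dilations.

\begin{lemma}\label{approx}
Fix $C_1$, let $R\geq1$, and suppose that $\eps=hR^\kappa$ is small enough. The following hold on $\{|z|_G\leq C_1R\}$.
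\begin{enumerate}
\item[(a)] One has
\[
P^2=\hat L+\sum_{1\leq|I|\leq2s}c_I\hat X^I,\qquad|\hat X^Jc_I|+|\hat X^JDc_I|\lesssim_J\eps .
\]
\item[(b)] Each $\hat X^I$ with $|I|\geq1$ is a linear combination, with bounded coefficients, of the $\X^J$ with $1\leq|J|\leq s|I|$. The same holds with $\hat X$ and $\X$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\X_j=\hat X_j+\sum a^h_{jk}\hat X_k$, with $a^h_{jk}(z)=h^{1-w_k}a_{jk}(\delta_hz)$. If $|J|\leq w_k$, then $\hat X^Ja_{jk}$ vanishes to homogeneous order $w_k-|J|$ at the origin. Hence
\[
|\hat X^Ja^h_{jk}|\lesssim h(1+|z|_G)^{w_k}\lesssim\eps\qquad\text{for all }J.
\]
The same applies to $Da_{jk}$, which also vanishes to order $w_k$. Now $P^2=-\sum\X_j^2-h\sum(\operatorname{div}X_j)\X_j$, and each $\hat X_k$ is a polynomial in the horizontal fields. This gives (a).

An iterated bracket of the $\X_j$ differs from the same bracket of the $\hat X_j$ by a combination of the $\hat X_k$ whose coefficients are $O(\eps)$, together with their derivatives. So suitable brackets form a frame whose transition matrix to $(\hat X_k)$ is boundedly invertible. This gives (b).
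\end{proof}

\subsection{Short times}
Let $t\geq1$, and assume that $\eps=ht^\kappa$ is small. We apply Lemma~\ref{approx} with $R=t$, and with $C_1$ so large that all the waves below are supported in its domain up to time $2t$.

On $G_x$, let $\hat v(\tau)=\hat P^{-1}\sin(\tau\hat P)f_x$. Then $\|\hat X^I\hat v\|_2\lesssim1$ for $|I|\geq1$. Viewed as a function on $M$, it therefore satisfies $\|\Box\hat v\|_2\lesssim\eps$. The energy inequality gives
\[
\|\cos(\tau P)f_x-\cos(\tau\hat P)f_x\|_2\lesssim\tau\eps\qquad(0\leq\tau\leq t).
\]
We pair this with $f_{x'}$, and use \eqref{data} together with $\|f_{x'}\|_1\lesssim1$. For all $x,x'$ we obtain
\begin{equation}\label{short}
|K(\tau,x,x')|\lesssim\la\tau\ra^{-\sigma}+|\tau|\eps\qquad(|\tau|\leq t).
\end{equation}

\subsection{Long times}
Set
\begin{equation}\label{vw}
v(\tau)=P^{-1}\sin(\tau P)\psi(P)f_x,\qquad w=\partial_\tau v=K(\tau,x,\cdot),
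\end{equation}
and let $S=\tau\partial_\tau+D$. Since $[\hat X^I,D]=|I|\hat X^I$ and $\Box v=0$, Lemma~\ref{approx}(a) gives
\[
\Box Sv=\sum_I\big((|I|-2)c_I-Dc_I\big)\hat X^Iv .
\]
By Lemma~\ref{approx} and (P2), $\|\Box Sv\|_{(Q)}\lesssim\eps$ for $0\leq\tau\leq2t$. The initial data of $Sv$ are bounded in all norms, and $Sw=\partial_\tau Sv-w$. So the energy inequality and (P3) give
\[
\|Sw(\tau)\|_\infty\lesssim1+t\eps\qquad(0\leq\tau\leq2t).
\]

We may assume $x'\in B(x,1+t)$, since $K(t,x,x')$ vanishes otherwise. Let $1\leq\ell\leq t$, and put $x'_\tau=\delta_{1+\tau/t}x'$ in our chart. The derivative of $w(t+\tau,x'_\tau)$ is $Sw/(t+\tau)$. Hence
\begin{equation}\label{persist}
|K(t+\tau,x,x'_\tau)-K(t,x,x')|\lesssim\ell\,(t^{-1}+\eps)\qquad(0\leq\tau\leq\ell).
\end{equation}

The vectors $e(\tau,y)=(\cos(\tau P)f_y,\sin(\tau P)f_y)$ are bounded in $L^2\oplus L^2$, and $\la e(\tau,y),e(\tau',y')\ra=K(\tau-\tau',y,y')$. By Cauchy--Schwarz and \eqref{short},
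\[
\Big|\frac1\ell\int_0^\ell K(t+\tau,x,x'_\tau)\,d\tau\Big|^2\lesssim\frac1{\ell^2}\int_0^\ell\!\!\int_0^\ell|K(\tau-\tau',x'_\tau,x'_{\tau'})|\,d\tau\,d\tau'\lesssim\ell^{-\sigma}+\ell\eps .
\]
Together with \eqref{persist}, this yields
\begin{equation}\label{long}
|K(t,x,x')|\lesssim\ell\,(t^{-1}+\eps)+\ell^{-\sigma/2}+(\ell\eps)^{1/2}.
\end{equation}

Set $\beta=\sigma/(2+2\sigma)$. If $t\eps\leq\eps^\beta$, then \eqref{goal} follows from \eqref{short}. Otherwise $t^{-1}\leq\eps^{1-\beta}$, and we take $\ell=\eps^{-1/(1+\sigma)}$. Then $\ell/t\leq\eps^\beta\leq1$, and every term in \eqref{long} is $O(\eps^\beta)$. So \eqref{goal} holds in both cases.

By Proposition~\ref{reduction}, this proves Theorem~\ref{general}, and the estimates of Theorem~\ref{main} under Assumption~\ref{flat}. In the latter case $\sigma=1/3$ gives $\beta=1/8$ and $q_0=22$. When Theorem~\ref{group} allows $\sigma=1/2$, one gets $q_0=16$.

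\section{Distributions of step two}\label{s5}

We now suppose that Assumption~\ref{rank} holds, and prove \eqref{goal} with $\kappa=1$. Thus $t\geq1$ and $ht$ is small. Let $2d$ be the maximal rank of the Levi forms.

The characteristic polynomial of $J_x(\mu)$ has the form $\lambda^{m-2d}p_{x,\mu}(\lambda)$. Set $\Delta_x(\mu)=p_{x,\mu}(0)$. This is a nonnegative homogeneous polynomial of degree $2d$ in $\mu$, and it is positive exactly where the rank is $2d$. By Assumption~\ref{rank}, it vanishes identically for no $x$. Compactness and the sublevel set estimate for polynomials give, uniformly in $x$,
\begin{equation}\label{remez}
\int_{\{\Delta_x(\mu)\leq\theta\}}\la\mu\ra^{-n}d\mu\lesssim\theta^{1/2d}.
\end{equation}

\subsection{The case $2d=m$}
Here we show that the solution on $G_x$ remains a good approximation up to times comparable to $1/h$. The center of $G_x$ is its second layer, so \eqref{data} holds uniformly with $\sigma=1/2$.

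\subsubsection{Coordinates}
We use the chart $(y,u)\mapsto\exp(\sum y_jX_j)\exp(\sum u_kT_k)x$. In it $\sum y_jX_j=\sum y_j\partial_{y_j}$, so $X_j=\partial_{y_j}$ on $\{y=0\}$. The $u_k$ component of $X_j$ is therefore $\sum_ib_{ij}^ky_i+O(|y|^2+|y||u|)$, with $b^k$ skew-symmetric. Computing brackets at the origin gives $b_{ij}^k=\frac12c_{ij}^k(x)$. Hence \eqref{chart} holds with $\kappa=2$ and
\[
\hat X_j=\partial_{y_j}+\frac12\sum_iy_iJ_x(\partial_u)_{ij},
\]
and in addition
\[
a_{jk}=O(|y|)\ \text{ if }w_k=1,\qquad a_{jk}=O(|y|^2+|y||u|)\ \text{ if }w_k=2 .
\]
After rescaling, the $a^h_{jk}$ and their first derivatives $\hat X_la_{jk}^h$ are $O(h\la y\ra^2(1+h|u|))$. Since $h^2|u|\lesssim1$ in the chart, the coefficients of $P^2-\hat L=\sum c_I\hat X^I$ satisfy, in the whole chart,
\begin{equation}\label{tube}
|c_I|\lesssim h\la y\ra^4(1+h|u|).
\end{equation}

\subsubsection{Weighted estimates}
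Write $\Delta=\Delta_x(\partial_u)=\det J_x(\partial_u)$. The next lemma trades powers of $y$ for central derivatives, in the spirit of Hebisch~\cite{He}.

\begin{lemma}\label{weights}
Let $U(\tau)=\Delta^7\hat P^{-1}\sin(\tau\hat P)g$, with $g\in C_c^\infty(G_x)$. For $|\alpha|\leq4$ and every $I$,
\[
\|y^\alpha\hat X^IU(\tau)\|_2+\la\tau\ra^{-1}\|u_ky^\alpha\hat X^IU(\tau)\|_2
\]
is bounded by a Schwartz seminorm of $g$, uniformly in $\tau$ and $x$.
\end{lemma}

\begin{proof}
The right invariant fields $\hat X_j^R$ commute with $\hat P$ and with the $\hat X_i$. They satisfy $\hat X_j-\hat X_j^R=\sum_iy_iJ_x(\partial_u)_{ij}$. By Cramer's rule,
\[
y_i\Delta=\sum_jq_{ij}(\partial_u)(\hat X_j-\hat X_j^R)
\]
for some polynomials $q_{ij}$. Call $V$ \emph{admissible} if $V=\hat P^{-1}\sin(\tau\hat P)g'$, where $g'$ is obtained from $g$ by applying right invariant fields. Recall that $\partial_{u_k}$ is a combination of brackets of the $\hat X_j$. Commute the factors $y_i$ past $\hat X^I$ and use the identity above. By induction, for $|\alpha|\leq l$ and $V$ admissible,
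\begin{equation}\label{trade}
y^\alpha\hat X^I\Delta^lV\ \text{ is a combination of terms }\ \hat X^J\Delta^{l-|\alpha|}V',\quad V'\text{ admissible}.
\end{equation}
If $|\alpha|<l$, each of these terms contains at least one derivative. It is therefore bounded in $L^2$, by conservation of energy. This proves the first bound.

By \eqref{trade}, for the second bound it suffices to estimate $u_k\hat X^JU'$, where $|J|\geq1$ and $U'=\Delta^2V'$. This differs from $\hat X^J(u_kU')$ by terms $y^\alpha\hat X^{J'}U'$ with $|\alpha|\leq1$, which are bounded. Moreover
\[
(\partial_\tau^2+\hat L)(u_kU')=-\sum_{i,j}c_{ij}^k(x)\,y_i\hat X_jU' ,
\]
and all derivatives $\hat X^{J'}$ of the right side are bounded in $L^2$. The energy inequality on $G_x$ now bounds $\hat X^J(u_kU')$ by $O(\la\tau\ra)$.
\end{proof}

\subsubsection{Conclusion}
Let $0<\theta<1$. In the rescaled chart, $f_x$ is bounded in the Schwartz space. Take its partial Fourier transform in $u$, and remove the region $\Delta_x(\mu)\lesssim\theta$ by a smooth cutoff. By \eqref{remez}, this changes $f_x$ by $O(\theta^{1/2m})$ in $L^2$. What remains equals $\Delta^7g_0$, where each Schwartz seminorm of $g_0$ is bounded by a power of $1/\theta$.

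Now cut $g_0$ off smoothly at distance $\theta^{-A}$, with $A$ a large constant. We obtain a function $g$, with the same type of seminorm bounds, such that
\[
\operatorname{supp}g\subset\{|z|_G\leq\theta^{-A}\},\qquad\|f_x-\Delta^7g\|_2\lesssim\theta^{1/2m}.
\]
Let $U$ be as in Lemma~\ref{weights}. If $h\theta^{-A}$ is small, $U$ is supported in the chart up to time $t$. After increasing $A$, \eqref{tube} and Lemma~\ref{weights} give $\|\Box U\|_2\lesssim h\theta^{-A}$ on $[0,t]$. The energy inequalities on $M$ and on $G_x$ then yield
\[
\|\cos(tP)f_x-\partial_tU\|_2\lesssim\theta^{1/2m}+ht\theta^{-A},\qquad\|\partial_tU-\cos(t\hat P)f_x\|_{L^2(G_x)}\lesssim\theta^{1/2m}.
\]
Pairing with $f_{x'}$ and using \eqref{data}, we find
\[
|K(t,x,x')|\lesssim t^{-1/2}+\theta^{1/2m}+ht\theta^{-A}.
\]
Choose $\theta=(ht)^{1/2A}$, so that $h\theta^{-A}\leq h^{1/2}$ is small. This proves \eqref{goal} with $\kappa=1$.

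\subsection{The case $2d<m$}
The matrix $M_x(\mu)=p_{x,\mu}(J_x(\mu))$ is a homogeneous polynomial of degree $2d$ in $\mu$, with coefficients smooth in $x$. Where the rank is $2d$, it equals $\Delta_x(\mu)\Pi$, where $\Pi$ is the orthogonal projection on $\ker J_x(\mu)$. In particular $M_x(\mu)J_x(\mu)=0$ for all $\mu$.

\subsubsection{Lorentz boosts}
We work in a fixed neighborhood of $x$ on which the frame is defined. Let $\cA$ denote the operators $\sum_Ib_I\X^I$ of bounded order whose coefficients are bounded in $C^\infty$, uniformly in $h$. The operators $\T_k=h^2T_k$ belong to $\cA$. Modulo $h\cA$, the coefficients and the $\T_k$ commute with all of $\cA$, and
\[
[\X_i,\X_j]\equiv J(\T)_{ij},\qquad P^2\equiv-\sum_j\X_j^2,\qquad[P^2,\X]\equiv2J(\T)\X .
\]
Here $\X$ is the column of the $\X_j$, and $J$ has its variable coefficients. Let $\M=M(\T)$, with any ordering of the factors. Since $MJ=0$,
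\begin{equation}\label{conserved}
[P^2,\M]\in h\cA,\qquad[P^2,\M\X]\in h\cA .
\end{equation}

Let $y_1,\dots,y_m$ be the first layer coordinates in \eqref{chart}, before rescaling, and put $\y=y/h$. On $B(x,1+t)$ we have $|\y|\lesssim t$ and $|X_iy_j-\delta_{ij}|\lesssim ht$. Define the vector valued operator
\[
\Gamma=\M(\tau\X+\y\,\partial_\tau).
\]
Then
\[
[\Box,\Gamma]=\tau[P^2,\M\X]+[P^2,\M]\,\y\,\partial_\tau+\M\big(2\X+[P^2,\y]\big)\partial_\tau ,
\]
where, modulo $h\cA$,
\[
2\X_j+[P^2,\y_j]\equiv2\sum_i(\delta_{ij}-X_iy_j)\X_i .
\]

Let $v$ and $w$ be as in \eqref{vw}. The operator $[P^2,\M\X]$ kills constants, so it has no term of order zero. By \eqref{conserved} and (P2), $\|\Box\Gamma v\|_{(N)}\lesssim ht$ on $[0,t]$ for every $N$. The same holds for $\Box\Gamma w$. We now apply the energy inequality and the identity $\partial_\tau\Gamma=\Gamma\partial_\tau+\M\X$. At time $t$ this gives
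\begin{equation}\label{boost}
\|\Gamma w\|_{(N)}+\|\Gamma\partial_\tau w\|_{(N)}\lesssim1+ht^2 .
\end{equation}

\subsubsection{An equation near the point $x'$}
Fix $x'\in B(x,1+t)$, and set
\[
\mathbf v=\y(x')/t,\qquad R=t^{1/2},\qquad\delta=t^{-1/2}+ht .
\]
Then $|\mathbf v|\lesssim1$, and $|\y-t\mathbf v|\lesssim R$ on $B(x',CR)$. Put $A_j=(\M\X)_j$ and $B_j=(\M\mathbf v)_j$. By \eqref{boost}, the functions $(A_j+B_j\partial_\tau)w$ and $(A_j+B_j\partial_\tau)\partial_\tau w$ are $O(\delta)$ in $L^2(B(x',CR))$ at time $t$. So are all their derivatives $\X^I$.

Apply $A_j$ to the first function and $B_j$ to the second, and subtract. Since $[A_j,B_j]\in h\cA$ and $\partial_\tau^2w=-P^2w$, we get
\[
\|\mathcal Bw(t)\|_{L^2(B(x',CR))}\lesssim\delta,\qquad\mathcal B=\sum_j\big(A_j^2+B_j^2P^2\big).
\]

Now pass to the rescaled chart \eqref{chart} centered at $x'$, with $\kappa=2$. Let $\hat{\mathcal B}$ be the left invariant operator on $G_{x'}$ obtained from $\mathcal B$ by freezing the coefficients at $x'$ and replacing $\X_j,\T_k,P^2$ by $\hat X_j,\hat T_k,\hat L$. Let $F=\Theta(\delta_{1/R}z)\,w(t)$, where $\Theta$ is a fixed cutoff equal to $1$ near the origin.

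As in Lemma~\ref{approx}, the coefficients of $\mathcal B-\hat{\mathcal B}$ are $O(hR^2)=O(ht)$ on the support of $F$. Commutators with the cutoff cost $O(1/R)$. Hence
\begin{equation}\label{F}
\|\hat{\mathcal B}F\|_2\lesssim\delta,\qquad\|(1+\hat L)^NF\|_2\lesssim_N1,\qquad F(0)=K(t,x,x').
\end{equation}

\subsubsection{Conclusion}
We use the Fourier transform of the step two group $G_{x'}$; see~\cite{MR}, and~\cite[Section~1.3]{BFG} for the inversion formula. The generic representations are indexed by $\mu$ with $\Delta(\mu)>0$ and by $\nu\in\ker J(\mu)$. Let $\pm i\eta_1,\dots,\pm i\eta_d$, with $\eta_j>0$, be the nonzero eigenvalues of $J(\mu)$. The Plancherel measure is a fixed multiple of $\eta_1\cdots\eta_d\,d\nu\,d\mu$.

In such a representation, $\hat T$ and $\Pi\hat X$ act as $i\mu$ and $i\nu$, up to signs. The operator $\hat L$ is diagonal in a Hermite basis indexed by $\alpha\in\mathbb N^d$, with eigenvalues
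\[
|\nu|^2+\zeta,\qquad\zeta=\sum_j(2\alpha_j+1)\eta_j .
\]
So $\hat{\mathcal B}$ is diagonal in the same basis, with eigenvalues
\[
b=\Delta(\mu)^2\big((c-1)|\nu|^2+c\,\zeta\big),\qquad c=|\Pi\mathbf v|^2 .
\]
The inversion formula, Cauchy--Schwarz, Plancherel's theorem and \eqref{F} give
\[
|F(0)|^2\lesssim\iint\sum_\alpha\frac{\eta_1\cdots\eta_d\,d\nu\,d\mu}{b^2/\delta^2+(1+|\nu|^2+\zeta)^{2N}} .
\]

Let $\vartheta=1/(8d)$. The denominator is at least $|b/\delta|^\vartheta(1+|\nu|^2+\zeta)^N$. As a polynomial in $\nu$, $b$ is quadratic, and its largest coefficient is at least
\[
\tfrac12\Delta^2\min(1,\zeta)\geq\tfrac12\min(\Delta^2,\Delta^3),
\]
because $\zeta\geq\Delta^{1/2d}$. Since $\vartheta<1/2$, it follows that
\[
\int|b|^{-\vartheta}\la\nu\ra^{-n}d\nu\lesssim1+\Delta(\mu)^{-3\vartheta}.
\]
Next, $\zeta\gtrsim|\mu|$, since $\mu\mapsto J(\mu)$ is injective. Also $\eta\sum_{l\geq0}(1+(2l+1)\eta)^{-2}\lesssim1$ for all $\eta>0$. For $N$ large we conclude that
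\[
|F(0)|^2\lesssim\delta^\vartheta\int\big(1+\Delta(\mu)^{-3\vartheta}\big)\la\mu\ra^{-n}d\mu\lesssim\delta^\vartheta .
\]
The last step uses \eqref{remez} and $3\vartheta<1/(2d)$. Thus
\[
|K(t,x,x')|\lesssim t^{-\vartheta/4}+(ht)^{\vartheta/2},
\]
which is \eqref{goal} with $\kappa=1$. By Proposition~\ref{reduction}, all the estimates of Theorem~\ref{main} are now proved.

\section{Optimality of the regularity}\label{s6}

Suppose that \eqref{str} holds for some $\gamma\geq0$. Let $f$ be a fixed nonzero test function in the rescaled chart at a point $x$. Then $\|f\|_2$ is comparable to $1$ and $\|f\|_{(N)}\lesssim1$. In the original normalization, $\|f\|_{H^\gamma}\lesssim h^{Q/2-\gamma}$.

For $0\leq\tau\leq c$, with $c$ small, we have $\|e^{i\tau P}f-f\|_2\leq\frac12\|f\|_2$. H\"older's inequality on the support of $f$ gives $\|e^{i\tau P}f\|_p\gtrsim1$. So the left side of \eqref{str} is at least a constant times $h^{Q/p+1/q}$. Letting $h\to0$, we find
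\[
\gamma\geq Q\Big(\frac12-\frac1p\Big)-\frac1q .
\]
The right side is positive in the range of Theorem~\ref{main}, so negative $\gamma$ are excluded as well. This completes the proof of Theorem~\ref{main}.\qed

\appendix
\section{Uniform decay in a compact family of groups}

\begin{proposition}
For every compact family of stratified groups of dimension at least two, there is $\sigma>0$ such that $\|k_t\|_\infty\lesssim\la t\ra^{-\sigma}$ uniformly in the family.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{s3}, and write $k_t^c$ to indicate the bracket. It suffices to treat $\chi=\varphi^2$ for one real $\varphi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,4]$. Other cutoffs follow by scaling, finite summation and convolution with kernels bounded in $L^1$.

By \eqref{rep} and Lemma~\ref{coef}, $|k_t(g)|\lesssim(1+\|\ad_{W(g)}\|)^{-1/2}$ uniformly. So we may assume that $t$ is large and $\|\ad_{W(g)}\|\leq t^{1/2}$.

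By homogeneity, $r^Qk_{rt}(\delta_rg)$ is the kernel of $e^{itP}\chi(P/r)$. Hence $|k_{rt}(\delta_rg)-k_t(g)|\lesssim r-1$ for $1\leq r\leq2$, by \eqref{trivial}. Let $1\leq\ell\leq t^{1/2}$ and $g_\tau=\delta_{1+\tau/t}g$. The function $k$ is positive definite on $\R\times G$. Arguing as for \eqref{long}, we get
\begin{equation}\label{app}
|k_t(g)|\lesssim\frac\ell t+\Big(\frac1{\ell^2}\int_0^\ell\!\!\int_0^\ell|k_{\tau-\tau'}(Y)|\,d\tau\,d\tau'\Big)^{1/2},\qquad Y=g_{\tau'}^{-1}g_\tau .
\end{equation}
The logarithmic derivative of $r\mapsto\delta_rg$ is $\delta_rW(g)/r$. Therefore $\|\Ad_Y-1\|\lesssim\ell t^{-1/2}$, and so $\|\ad_Y\|\lesssim\ell t^{-1/2}$.

The push-forward formula of Section~\ref{prelim} defines $k^c_\tau$ for all graded skew-symmetric maps $c$ near the family. For this we fix a basis of the free algebra made of iterated brackets. By Hulanicki's theorem there is $N\geq1$ such that
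\[
|k^c_\tau(Y)|+|\nabla_{c,Y}k_\tau^c(Y)|\lesssim\la\tau\ra^N\la Y\ra^{-1}.
\]
If $|Y|\geq\ell^{N+1}$, the integrand in \eqref{app} is thus $O(1/\ell)$.

Suppose now that $|Y|<\ell^{N+1}$. The pairs $(c',Y')$ such that $c'$ is a graded Lie bracket and $Y'$ is central for $c'$ form a real algebraic set. Apply the \L ojasiewicz inequality~\cite[Theorem~6.4]{BM} at the point $(c,\ell^{-N-1}Y)$, which ranges in a compact set. It gives $\alpha\in(0,1]$, depending only on the family, and such a pair with
\[
|c-c'|\lesssim t^{-\alpha},\qquad|Y-Y'|\lesssim\ell^{N+1}t^{-\alpha}.
\]
For $t$ large, $c'$ is stratified and lies in a fixed compact family. Since $Y'$ is central for $c'$, Remark~\ref{uniform} applies, and
\[
|k^c_{\tau-\tau'}(Y)|\lesssim\la\tau-\tau'\ra^{-1/3}+\ell^{2N+1}t^{-\alpha}.
\]
With $\ell=t^{\alpha/(2N+2)}$, inequality \eqref{app} gives $|k_t(g)|\lesssim\ell^{-1/6}$.
\end{proof}

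\end{document}
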